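\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks]{hyperref}

\declaretheorem[name=Theorem,parent=section]{theorem}
\declaretheorem[name=Proposition,sibling=theorem]{proposition}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Definition,sibling=theorem,style=definition]{definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\un}{\mathsf{D}}
\newcommand{\gate}{\mathsf{G}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\LC}{L}
\DeclareMathOperator{\EC}{E}

\title{A Gap in the Complexity of Kronecker Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

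\begin{abstract}
\noindent
The linear complexity of a matrix is the number of arithmetic operations
needed to multiply it by a vector. Many basic transforms, among them the
Walsh--Hadamard transform and the subset zeta transform, are Kronecker powers
of a fixed matrix. Yates (1937) computed them in $O(N\log N)$ operations, where
$N$ is the dimension. Whether $O(N)$ operations suffice is a long-standing
question. The lower bound of Morgenstern (1973) requires bounded coefficients,
and the criterion of Valiant (1977) does not apply because Kronecker powers are
not rigid. We answer the question for every complex base matrix. If the base is
invertible and not monomial, then its powers need $\Omega(N\sqrt{\log N})$
operations, with no restriction on depth or coefficients. In every other case
$O(N)$ operations suffice. The lower bound holds even for sparse linear systems
that only define the transform implicitly. The proof takes one deep result as
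given, the existence of Euclidean spectral prices for tensors in the plane
(OpenAI preprint, November 2026). From these prices we build a multiplicative
measure on matrices. We bound this measure for sparse systems by a low-rank
perturbation of the resolvent, which replaces graph-theoretic depth reduction.
\end{abstract}

\section{Introduction}

We prove a superlinear lower bound on the cost of applying a Kronecker power of
a matrix to a vector. Such powers occur throughout algorithm design, coding
theory, statistics and the simulation of quantum circuits. They have also been
standard candidates in the problem, going back to Valiant~\cite{Val}, of
exhibiting an explicit matrix without linear circuits of linear size. That
problem has resisted attack even for circuits of logarithmic depth; see
\cite[Chapter~13]{BCS} and~\cite{Lok}.

Our results are as follows.
\begin{itemize}
\item The Walsh--Hadamard transform and the subset zeta transform in dimension
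$N$ need $\Omega(N\sqrt{\log N})$ arithmetic operations over $\C$, for circuits
of any depth and with any coefficients.
\item The Kronecker powers of any fixed matrix have complexity either $O(N)$ or
$\Omega(N\sqrt{\log N})$, and a simple criterion decides between the two cases.
\item The lower bound extends to Kronecker products with different factors, and
to the character table of every finite abelian group.
\item All of these lower bounds hold in a stronger model, in which solving a
sparse linear system is free.
\end{itemize}

The lower bounds depend on the existence theorem for Euclidean spectral prices
from the recent preprint~\cite{Euc}. We state it as Theorem~\ref{thm:prices}
and do not reprove it. Apart from this theorem and textbook algebra, the paper
is self-contained. The remainder of the introduction gives precise statements.

\subsection{Linear circuits, linear systems and Kronecker powers}

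All matrices are complex, and logarithms are to base two. A \emph{linear
circuit} starts from inputs $x_1,\dots,x_q$. Each gate computes
$\alpha u+\beta v$, where $u,v$ are inputs or earlier gates and
$\alpha,\beta\in\C$ are arbitrary. The \emph{linear complexity} $\LC(M)$ of a
matrix $M$ is the least number of gates in a circuit that computes all
coordinates of $Mx$. Nonlinear operations do not help. Indeed, differentiating
an arithmetic circuit over $\{+,-,\times,\div\}$ for $Mx$ at a generic point
gives a linear circuit for $Mx$ with no more gates.

We will bound a more permissive quantity from below. A \emph{system} for an
$N\times N$ matrix $M$ is a set of homogeneous linear equations in variables
$x,y\in\C^N$ and any number of auxiliary variables, such that
\begin{enumerate}[(i)]
\item each equation involves at most three variables, and
\item the projection of the solution space to $(x,y)$ is
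$\{(x,Mx):x\in\C^N\}$.
\end{enumerate}
The \emph{implicit complexity} $\EC(M)$ is the least number of equations in a
system for $M$. A circuit gives one equation per gate and one per output, so
\begin{equation}\label{eq:EL}
\EC(M)\le \LC(M)+N.
\end{equation}
Unlike a circuit, a system may have cyclic dependencies. Condition~(i) is only
a normalization: by introducing partial sums, a system with $t$ nonzero
coefficients can be rewritten as at most $t$ equations satisfying~(i).

The Kronecker product $M\otimes M'$ has entries $M_{xy}M'_{x'y'}$, with rows
indexed by $(x,x')$ and columns by $(y,y')$. The $m$th Kronecker powers of
\[
\begin{pmatrix}1&1\\1&-1\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}1&0\\1&1\end{pmatrix}
\]
are the \emph{Walsh--Hadamard transform} and the \emph{subset zeta transform}
in dimension $2^m$. A square matrix is \emph{monomial} if every row and every
column contains exactly one nonzero entry.

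\subsection{A gap in the complexity of Kronecker powers}

Yates's algorithm~\cite{Yat} applies a Kronecker power one factor at a time and
uses $O(N\log N)$ gates. Our main theorem determines when linear size is
possible.

\begin{restatable}[Complexity gap]{theorem}{thmgap}\label{thm:gap}
Fix a nonzero matrix $M\in\C^{p\times q}$ and write $N=\max(p,q)^m$. As
$m\to\infty$, exactly one of the following holds:
\begin{enumerate}[\upshape(a)]
\item $M$ is monomial or has rank less than $\max(p,q)$, and
$\LC(M^{\otimes m})=O(N)$;
\item $M$ is square, invertible and not monomial, and
$\LC(M^{\otimes m})=\Omega(N\sqrt{\log N})$.
\end{enumerate}
\end{restatable}

Both matrices displayed above fall under~(b). In particular, the zeta transform
is an explicit matrix with entries in $\{0,1\}$ whose linear complexity over
$\C$ is superlinear.

\subsection{Kronecker products and character tables}

The lower bound holds for implicit complexity, and the factors need not be
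equal.

\begin{restatable}{theorem}{thmproducts}\label{thm:products}
There are absolute constants $c,N_0>0$ with the following property. If
$M_1,\dots,M_m\in\GL_q(\C)$ are not monomial and $N=q^m\ge N_0$, then
\[
\EC(M_1\otimes\dots\otimes M_m)\ \ge\ \frac{c}{q^2}\,N\sqrt{\log N}-2N.
\]
\end{restatable}

We obtain this by reduction to a highly symmetric case. For a finite abelian
group $\Gamma=\bigoplus_j\Z/d_j\Z$, put
$\chi(x,y)=\prod_j\exp(2\pi\mathrm{i}\,x_jy_j/d_j)$. The \emph{character table}
of $\Gamma$ is the matrix $F_\Gamma=(\chi(x,y))_{x,y\in\Gamma}$. For
$\Gamma=(\Z/2\Z)^m$ it is the Walsh--Hadamard transform.

\begin{restatable}{theorem}{thmcharacters}\label{thm:characters}
Every finite abelian group $\Gamma$ of sufficiently large order $N$ satisfies
\[
\EC(F_\Gamma)\ \ge\ 2^{-31}N\sqrt{\log N}.
\]
\end{restatable}

We have not tried to optimize the constant.

\subsection{A multiplicative measure and algebraic depth reduction}

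The proof of Theorem~\ref{thm:characters} has two parts. In the first we
construct a function $\mu$ from square matrices to $[0,1]$ that is subadditive
under sums and multiplicative under Kronecker products. It depends on the width
$\ell$ of a rectangle in the plane. For $\ell=4/\sqrt{\log N}$ it is small on
$N\times N$ matrices of rank at most $\varepsilon N$, for a small constant
$\varepsilon$. It is also small on matrices with $2^{o(\sqrt{\log N})}$ nonzero
entries per row. On every character table it equals one.

In the second part we show that a small system forces $\mu$ to be small. A
matrix with a system of $s$ equations is a submatrix of $(I-A)^{-1}$, where $A$
is a sparse matrix of order $O(s)$. Valiant's method shortens the paths in the
graph of $A$ by deleting edges, and this needs a hypothesis on the graph. We
cut the blocks of the rational canonical form of $A$ instead. For any $D$, a
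perturbation of rank $O(s/D)$ turns $(I-zA)^{-1}$ into a polynomial in $z$ of
degree $O(D)$, up to a scalar factor.

The perturbation destroys sparsity. What survives is that the polynomial is the
sum of a power series with sparse initial coefficients and a power series of
low rank. Truncating the second series can raise its rank by a large factor.
For Kronecker powers, however, truncation changes our bound on $\mu$ only by a
factor polynomial in the exponent. Since $\mu$ is multiplicative, this loss
disappears in the limit.

\subsection{Related work}

\paragraph{Lower bounds in restricted models.}
Morgenstern~\cite{Mor} proved an $\Omega(N\log N)$ bound for unnormalized
Fourier transforms when the coefficients are bounded. Ailon~\cite{Ail} obtained
such a bound for normalized transforms and unitary gates. For the zeta
transform, $\frac12N\log N$ additions are necessary when cancellation is
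forbidden~\cite{BF}. For constant depth and unbounded fan-in, slightly
superlinear bounds follow from connectivity arguments~\cite{Pud}. Superlinear
bounds for unrestricted circuits are known for matrices with algebraically
independent or very rapidly growing entries~\cite{SS}. We know of no published
superlinear bound for a Kronecker power in the unrestricted model.

\paragraph{Non-rigidity.}
Valiant~\cite{Val} showed that a matrix with circuits of linear size and
logarithmic depth is the sum of a matrix of rank $o(N)$ and a matrix with
$N^{1+o(1)}$ nonzero entries. Such decompositions turn out to exist for the
Walsh--Hadamard transform~\cite{AW}, for all abelian character
tables~\cite{DL}, and for all Kronecker powers~\cite{Alm}. Alman and
Rao~\cite{AR} used non-rigidity to improve the leading constant in the cost of
the Walsh--Hadamard transform. Our results show that, in the cases covered by
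Theorems~\ref{thm:products} and~\ref{thm:characters}, these non-rigid matrices
still have no circuits of linear size.

\paragraph{Euclidean spectral prices.}
Spectral points were introduced by Strassen~\cite{Str88}. The Euclidean
families that we use are from~\cite{Euc}; see \cite{BT,Feng} for expositions.
Liu and Zhou~\cite{LZ} applied them to stabilizer rank.
Feng~\cite[Section~14]{Feng} bounds the widths in a sum of two tensor networks
by comparing prices on a rectangle, and our measure uses a comparison of the
same kind. Lemma~\ref{lem:copy} is a form of the shared-leg separation
in~\cite[Proposition~3.1]{Nine}.

\subsection{Applications}

\paragraph{Convolutions on the Boolean cube.}
Subset convolution with the all-ones vector is the zeta transform. Convolution
on $(\Z/2\Z)^m$ with the vector $(1,2)^{\otimes m}$ is the $m$th Kronecker
power of $\left(\begin{smallmatrix}1&2\\2&1\end{smallmatrix}\right)$. By
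Theorem~\ref{thm:gap}, both bilinear operations need arithmetic circuits of
size $\Omega(2^m\sqrt m)$ over $\C$.

\paragraph{Simulation of quantum circuits.}
By Theorem~\ref{thm:products}, applying a fixed layer of $m$ non-monomial
single-qubit gates to an arbitrary vector of $2^m$ amplitudes needs
$\Omega(2^m\sqrt m)$ arithmetic operations. The constant does not depend on the
gates.

\paragraph{Inverses of sparse matrices.}
Suppose that an $N\times N$ matrix $M$ is a submatrix of $K^{-1}$, where $K$
has $t$ nonzero entries. Then $\EC(M)\le t+O(N)$. For the Walsh--Hadamard
matrix this forces $t=\Omega(N\sqrt{\log N})$, whatever the order of $K$.

\section{Restriction, shared labels and prices}\label{sec:prices}

This section fixes notation, states the theorem that we take from~\cite{Euc},
and derives two consequences.

\begin{definition}
Let $S\subset\R^2$ be a finite set, whose elements we call \emph{sites}. A
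\emph{tensor on $S$} is an element of $\bigotimes_{P\in S}V_P$, where the $V_P$
are finite-dimensional complex vector spaces. We write $T'\le T$, and call $T'$
a \emph{restriction} of $T$, if $T'$ is obtained from $T$ by applying a linear
map at each site.
\end{definition}

A tensor on $S$ is also a tensor on any larger set, with $V_P=\C$ at the new
sites. The product $T\otimes T'$ and the direct sum $T\oplus T'$ are formed
site by site. We write $e_x^P$ for a basis vector in a factor located at $P$.

\begin{definition}
For a nonempty finite set $I\subset\R^2$, the \emph{shared label} with $d$
values on $I$ is
\[
\un_I(d)=\sum_{x=1}^d\ \bigotimes_{P\in I}e_x^P.
\]
We let $\Delta(I)$ be half the perimeter of the convex hull of $I$, where the
perimeter of a segment is twice its length.
\end{definition}

Thus $\Delta(\{P,Q\})=|PQ|$ and
$\Delta(\{P,Q,Z\})=\frac12(|PQ|+|PZ|+|QZ|)$, also for collinear points. The
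following is \cite[Theorems~1.1 and~5.3]{Euc} over $\C$, in the formulation
given in~\cite{Feng}.

\begin{theorem}[Euclidean spectral prices \cite{Euc}]\label{thm:prices}
There is a real-valued function $\pr$ on nonzero tensors on finite subsets of
$\R^2$, unchanged by adding sites with $V_P=\C$, with the following properties.
\begin{enumerate}[\upshape(i)]
\item For each finite $S$ with $|S|\ge2$, put
$\varphi_S(T)=2^{\pr(T)/\Delta(S)}$ and $\varphi_S(0)=0$. On tensors on $S$,
the function $\varphi_S$ is monotone under restriction, additive under
$\oplus$, and multiplicative under $\otimes$.
\item For all $I$ and $d$ we have $\pr(\un_I(d))=\Delta(I)\log d$.
\end{enumerate}
\end{theorem}

We fix one such function and call $\pr(T)$ the \emph{price} of $T$. Prices are
monotone under restriction and additive under $\otimes$. A linear combination
of tensors is a restriction of their direct sum, so
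\begin{equation}\label{eq:subadd}
\varphi_S\Bigl(\sum_j c_jT_j\Bigr)\le\sum_j\varphi_S(T_j)
\qquad\text{for all }c_j\in\C.
\end{equation}
The first consequence is the usual interpolation argument of Bini~\cite{Bin}.

\begin{lemma}\label{lem:degen}
Let $T(\varepsilon)=T_0+\varepsilon T_1+\dots+\varepsilon^eT_e$ with
$T_0\ne0$. If $T(\varepsilon)\le T$ for all $\varepsilon\ne0$, then
$\pr(T_0)\le\pr(T)$.
\end{lemma}
\begin{proof}
The tensor $T_0^{\otimes k}$ is a linear combination of $ek+1$ values of
$T(\varepsilon)^{\otimes k}$ at nonzero points. By~\eqref{eq:subadd} we get
$\varphi_S(T_0)^k\le(ek+1)\varphi_S(T)^k$. Take $k$th roots and let
$k\to\infty$.
\end{proof}

The second consequence bounds the cost of copying a label that two sites
already share. The construction follows~\cite{Nine}, and its quadratic weights
go back to Strassen~\cite{Str87}.

\begin{lemma}[Copying a label]\label{lem:copy}
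Let $P,Q,Z$ be distinct sites. Let $T_0,\dots,T_{N-1}$ be tensors in a common
space, not all zero, and put
\[
T=\sum_x e_x^P\otimes e_x^Q\otimes T_x,
\qquad
T'=\sum_x e_x^Z\otimes e_x^P\otimes e_x^Q\otimes T_x.
\]
Then $\pr(T')\le\pr(T)+\frac12\bigl(|ZP|+|ZQ|-|PQ|\bigr)\log N$.
\end{lemma}
\begin{proof}
By evaluation and interpolation, the polynomial multiplication tensor
\[
K=\sum_{u,z=0}^{N-1}e_u^P\otimes e_{u+z}^Q\otimes e_z^Z
\]
is a restriction of $\un_{\{P,Q,Z\}}(2N)$. In $T\otimes K$, rescale the basis
vector $(x,u)$ at $P$ by $\varepsilon^{x^2+2xu}$, the vector $(x,v)$ at $Q$ by
$\varepsilon^{-2xv}$, and the vector $z$ at $Z$ by $\varepsilon^{z^2}$. On the
support we have $v=u+z$, so the total exponent is $(x-z)^2$. The constant term
consists of the summands with $z=x$. After relabelling $(x,u+x)$ as $(x,u)$ at
$Q$, it becomes $T'\otimes\un_{\{P,Q\}}(N)$. Lemma~\ref{lem:degen} gives
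\[
\pr(T')+|PQ|\log N\le\pr(T)+\Delta(\{P,Q,Z\})(1+\log N).
\]
Apply this inequality to $T^{\otimes k}$, whose label takes $N^k$ values.
Dividing by $k$ and letting $k\to\infty$ proves the claim.
\end{proof}

A copy of a label can also be \emph{erased}, by the functional $e_x\mapsto1$.
This is a restriction, so it does not raise the price.

\section{A multiplicative measure on matrices}\label{sec:measure}

We now define the measure and bound it on sparse matrices and on matrices of
low rank. Fix $0<\ell<1$ and put
\[
h=\sqrt{1-\ell^2},\qquad \delta=\ell+h\ge1.
\]
Consider the rectangle with corners
\[
X=(0,h/2),\quad X'=(\ell,h/2),\quad Y=(0,-h/2),\quad Y'=(\ell,-h/2).
\]
Its diagonals have length one, and its set of corners $S$ has
$\Delta(S)=\delta$.

\begin{definition}
For an $N\times N$ matrix $M$, let
\[
\gate(M)=\sum_{x,y}M_{xy}\;
e_x^X\otimes e_x^{X'}\otimes e_y^Y\otimes e_y^{Y'},
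\qquad
\mu(M)=\frac{\varphi_S(\gate(M))}{N^{(1+\ell)/\delta}}.
\]
\end{definition}

For $M\ne0$ this means that
\begin{equation}\label{eq:mu}
\delta\log\mu(M)=\pr(\gate(M))-(1+\ell)\log N.
\end{equation}

\begin{lemma}\label{lem:basic}
The measure $\mu$ is invariant under permutations of rows and of columns, and
it satisfies
\[
\mu\Bigl(\sum_jc_jM_j\Bigr)\le\sum_j\mu(M_j),\qquad
\mu(M\otimes M')=\mu(M)\mu(M'),\qquad
\mu(M)\le1.
\]
\end{lemma}
\begin{proof}
The map $\gate$ is linear and takes Kronecker products to products of tensors.
Permutations of rows and columns act on $\gate(M)$ by local isomorphisms. This
gives everything except the last inequality.

Let $O$ be the centre of the rectangle. Start from
$\un_{\{X,X',O\}}(N)\otimes\un_{\{Y,Y',O\}}(N)$ and apply the functional
$e_x\otimes e_y\mapsto M_{xy}$ at $O$. The result is $\gate(M)$. Each of the
two triangles has half-perimeter $(1+\ell)/2$, so for $M\ne0$ we have
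\begin{equation}\label{eq:max}
\pr(\gate(M))\le(1+\ell)\log N.
\end{equation}
By~\eqref{eq:mu}, this says that $\mu(M)\le1$.
\end{proof}

The proof of~\eqref{eq:max} applies equally to any translate of the rectangle.

\begin{lemma}[Sparse matrices]\label{lem:sparse}
Let $t\ge1$ be an integer. If each row of an $N\times N$ matrix $M$ has at most
$t$ nonzero entries, then
\[
\mu(M)\le N^{-(1-h)/\delta}\,t^{\ell}.
\]
\end{lemma}
\begin{proof}
We may assume $M\ne0$. Write row $x$ as $\sum_{j=1}^tc(x,j)\,e_{y(x,j)}$,
allowing zero coefficients. In $\un_S(N)\otimes\un_{\{Y,Y'\}}(t)$, the sites
$Y$ and $Y'$ both hold a pair $(x,j)$. Map this pair to $c(x,j)\,e_{y(x,j)}$ at
$Y$ and to $e_{y(x,j)}$ at $Y'$. The result is $\gate(M)$, so
\[
\pr(\gate(M))\le(\ell+h)\log N+\ell\log t.
\]
The claim follows from~\eqref{eq:mu} and $\delta\ge1$.
\end{proof}

\begin{lemma}[Matrices of low rank]\label{lem:rank}
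If an $N\times N$ matrix $M$ has rank $r\ge1$, then
\[
\delta\log\mu(M)\le\Bigl(\frac1h-1\Bigr)\log N-\frac h2\log\frac Nr.
\]
\end{lemma}
\begin{proof}
Write $M_{xy}=\sum_{j=1}^rU_{xj}V_{jy}$. Let $P=(\ell/2,h/4)$ and
$Q=(\ell/2,-h/4)$. Start from
\[
\un_{\{X,X',P\}}(N)\otimes\un_{\{P,Q\}}(r)\otimes\un_{\{Y,Y',Q\}}(N).
\]
Apply $e_x\otimes e_j\mapsto U_{xj}$ at $P$ and $e_j\otimes e_y\mapsto V_{jy}$
at $Q$. The result is $\gate(M)$, and therefore
\[
\pr(\gate(M))\le\Bigl(\ell+\sqrt{\ell^2+h^2/4}\Bigr)\log N+\frac h2\log r.
\]
Now use $\sqrt{\ell^2+h^2/4}\le h/2+\ell^2/h=1/h-h/2$ and~\eqref{eq:mu}.
\end{proof}

\section{Character tables have maximal measure}\label{sec:characters}

In this section we show that character tables attain the bound~\eqref{eq:max}.
We join two copies of $\gate(F_\Gamma)$ so as to produce two crossing wires,
whose price is known. The algebraic identity behind this is familiar in quantum
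computing: two opposite controlled-NOT gates are locally equivalent to a swap
followed by a controlled phase; see for instance~\cite{SchS}. We choose the
positions of the sites so that no price is lost in the limit.

\begin{proposition}\label{prop:one}
For every $0<\ell<1$ and every finite abelian group $\Gamma$, we have
$\mu(F_\Gamma)=1$.
\end{proposition}
\begin{proof}
Put $N=|\Gamma|$ and $n=\log N$. For signs $\sigma,\tau\in\{+,-\}$ and a real
number $\lambda>1$, define the sites
\[
P_\tau=(0,\tau h/2),\qquad
R_{\sigma\tau}=(\sigma\ell,\tau h/2),\qquad
Z_{\sigma\tau}=\bigl(\sigma\lambda\ell,\ \tau(\lambda-\tfrac12)h\bigr).
\]
Consider the tensors
\[
T_\sigma=\sum_{x,y\in\Gamma}\chi(x,y)\;
e_x^{P_+}\otimes e_x^{R_{\sigma+}}\otimes e_y^{P_-}\otimes e_y^{R_{\sigma-}}.
\]
Then $T_+=\gate(F_\Gamma)$, and $T_-$ is the same tensor on the adjacent
rectangle. By~\eqref{eq:max}, each has price at most $(1+\ell)n$. It is
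therefore enough to prove that
\begin{equation}\label{eq:two}
\pr(T_-)+\pr(T_+)\ge2(1+\ell)n.
\end{equation}
We transform $T_-\otimes T_+$ in three steps. Denote the labels of $T_-$ by
$x,y$ and those of $T_+$ by $x',y'$. All terms $o(1)$ refer to
$\lambda\to\infty$.

\emph{Moving the outer copies.}
For each $\sigma$ and $\tau$, copy the label shared by $P_\tau$ and
$R_{\sigma\tau}$ to $Z_{\sigma\tau}$, and then erase it at $R_{\sigma\tau}$.
The relevant distances are
\[
|P_\tau R_{\sigma\tau}|=\ell,\qquad
|Z_{\sigma\tau}R_{\sigma\tau}|=\lambda-1,\qquad
|Z_{\sigma\tau}P_\tau|=\sqrt{\lambda^2-2\lambda h^2+h^2}=\lambda-h^2+o(1).
\]
By Lemma~\ref{lem:copy}, the four operations together raise the price by at
most
\begin{equation}\label{eq:cost}
\bigl(4\lambda-2h^2-2(1+\ell)+o(1)\bigr)\,n.
\end{equation}

\emph{Joining the two tensors.}
Apply the functional $e_x\otimes e_{x'}\mapsto\chi(x,x')$ at $P_+$ and the
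functional $e_y\otimes e_{y'}\mapsto\chi(y,y')$ at $P_-$. Since $\chi$ is a
symmetric bicharacter,
\[
\chi(x,y)\chi(x',y')\chi(x,x')\chi(y,y')=\chi(x+y',\,y+x').
\]
So we obtain the tensor
\[
\sum_{x,y,x',y'}\chi(x+y',\,y+x')\;
e_x^{Z_{-+}}\otimes e_{y'}^{Z_{+-}}\otimes e_y^{Z_{--}}\otimes e_{x'}^{Z_{++}}.
\]
Orthogonality of characters gives
$\chi(a,b)=N^{-1}\sum_{u,v}\chi(u,v)^{-1}\chi(u,a)\chi(v,b)$. Hence, in the
basis $f_u=\sum_x\chi(u,x)e_x$, our tensor equals
\[
\frac1N\sum_{u,v\in\Gamma}\chi(u,v)^{-1}\;
f_u^{Z_{-+}}\otimes f_u^{Z_{+-}}\otimes f_v^{Z_{--}}\otimes f_v^{Z_{++}}.
\]

\emph{Removing the phase.}
The origin lies on both segments $Z_{-+}Z_{+-}$ and $Z_{--}Z_{++}$. By
Lemma~\ref{lem:copy}, copying $u$ and $v$ to the origin does not raise the
price. There we apply the functional $(u,v)\mapsto N\chi(u,v)$. This leaves
\[
\un_{\{Z_{-+},Z_{+-}\}}(N)\otimes\un_{\{Z_{--},Z_{++}\}}(N),
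\]
whose price is
\[
4n\sqrt{\lambda^2-\lambda h^2+h^2/4}=\bigl(4\lambda-2h^2+o(1)\bigr)\,n.
\]
This number is at most $\pr(T_-)+\pr(T_+)$ plus the quantity~\eqref{eq:cost}.
Letting $\lambda\to\infty$ gives~\eqref{eq:two}.
\end{proof}

\section{Sparse systems and low-rank perturbations}\label{sec:systems}

In this section we bound $\mu$ in terms of implicit complexity and deduce
Theorem~\ref{thm:characters}.

\begin{proposition}\label{prop:upper}
Let $M$ be an $N\times N$ matrix with $\EC(M)=s$, and let $D\ge1$ be an
integer. Put $\iota=N^{-(1-h)/\delta}$, and let $\eta$ be the supremum of $\mu$
over all $N\times N$ matrices of rank at most $4s/D$. Then
\[
\mu(M)\le\eta+(\iota+\eta)\,2^{(4D+2)\ell}.
\]
\end{proposition}

We prepare the proof with two lemmas of linear algebra. The first puts a system
into normal form.

\begin{lemma}\label{lem:normal}
Let $M$ be an $N\times N$ matrix with $\EC(M)=s$. There is a square matrix $A$
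of order at most $2s$, with at most two nonzero entries in each row, such that
$I-A$ is invertible and $M$ is a submatrix of $(I-A)^{-1}$.
\end{lemma}
\begin{proof}
Write an optimal system as $Ku=K'x$, where $u$ consists of $y$ and the
auxiliary variables. Choose an invertible submatrix $K_0$ of $K$ of order
$\rk K$, and let $J$ be its set of columns. Every variable $y_i$ belongs to
$J$. Otherwise its column would be a combination of the columns in $J$, and the
system would have a solution with $x=0$ and $y_i=1$. In particular
$N\le|J|\le s$.

For every $x$ the system is solvable. Since the columns in $J$ span the column
space of $K$, it has a solution supported on $J$. This solution has $y=Mx$, and
it is determined by the equations corresponding to the rows of $K_0$. We keep
only those equations and set the variables of $u$ outside $J$ to zero.

As $\det K_0\ne0$, we can permute and rescale the equations so that the
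diagonal entries of $K_0$ equal one. Each equation now expresses one variable
in $J$ as a combination of at most two other variables. With $v=(x,u_J)$ the
system reads $v=Av+(x,0)$, where the rows of $A$ indexed by $x$ are zero and
the other rows have at most two nonzero entries. The matrix $I-A$ is block
triangular with diagonal blocks $I$ and $K_0$, so it is invertible. Its order
is $N+|J|\le2s$. The submatrix of $(I-A)^{-1}$ with rows $y$ and columns $x$ is
$M$.
\end{proof}

The second lemma lowers the degree of the minimal polynomial. Cutting a long
cyclic module into short pieces is the simplest case of hyperfiniteness in the
rank metric; compare~\cite{Ele}.

\begin{lemma}\label{lem:cut}
Let $A$ be a square matrix of order $w$ such that $I-A$ is invertible, and let
$D\ge1$ be an integer. There are a matrix $A'$ and a polynomial $f$ such that
\[
\rk(A-A')\le 2w/D,\qquad \deg f\le2D,\qquad f(A')=0,\qquad f(1)\ne0.
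\]
\end{lemma}
\begin{proof}
Decompose $\C^w$ into cyclic subspaces for $A$ whose minimal polynomials are
the invariant factors $f_1\mid f_2\mid\cdots$. Let $f_0$ be the last invariant
factor of degree at most $D$, or let $f_0=1$ if there is none. Then
$f_0(1)\ne0$, because $1$ is not an eigenvalue of $A$. On the cyclic subspaces
of dimension at most $D$ we put $A'=A$. There $f_0(A')=0$.

A cyclic subspace of dimension $d>D$ has a basis $b_1,\dots,b_d$ with
$Ab_j=b_{j+1}$ for $j<d$. Put $A'b_j=0$ if $D\mid j$ or $j=d$, and put
$A'b_j=b_{j+1}$ otherwise. On this subspace $(A')^D=0$, and $A-A'$ has rank at
most $\lceil d/D\rceil\le2d/D$. Summing over the subspaces gives the rank
bound, and $f(t)=t^Df_0(t)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Take $A$ from Lemma~\ref{lem:normal} and write $M=C(I-A)^{-1}B$, where $B$ is a
coordinate inclusion and $C$ is a coordinate projection. Take $A'$ and $f$ from
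Lemma~\ref{lem:cut}, and put $r=\rk(A-A')\le4s/D$.

\emph{Passing to a polynomial.}
Let $e=\deg f$ and $g(z)=z^ef(1/z)/f(1)$, so that $g(1)=1$. Since $f(A')=0$, we
have $f(t)I=(tI-A')W(t)$ for a matrix polynomial $W$ of degree $e-1$.
Substituting $t=1/z$ shows that $I-A'$ is invertible and that
\[
\Pi(z)=g(z)\,C(I-zA')^{-1}B
\]
is a matrix polynomial of degree less than $2D$, with
$\Pi(1)=C(I-A')^{-1}B$. Consider the resolvent identity
\begin{equation}\label{eq:resolvent}
(I-zA')^{-1}-(I-zA)^{-1}=z\,(I-zA')^{-1}(A'-A)(I-zA)^{-1}.
\end{equation}
At $z=1$ it shows that $M-\Pi(1)$ has rank at most $r$. Hence
\begin{equation}\label{eq:first}
\mu(M)\le\eta+\mu(\Pi(1)).
\end{equation}

\emph{Splitting the polynomial.}
Read as an identity of formal power series, \eqref{eq:resolvent} gives
\[
\Pi(z)=\Sigma(z)+U(z)V(z),\qquad
\Sigma(z)=g(z)\sum_{j\ge0}z^j\,CA^jB,
\]
where $U$ and $V$ are matrices of power series of sizes $N\times r$ and
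$r\times N$. Each row of $A^j$ has at most $2^j$ nonzero entries. Therefore
each row of the coefficient $[z^j]\Sigma(z)$ has at most $2^{j+1}$ nonzero
entries.

Fix $k\ge1$. Truncate $U$ and $V$ after degree $2Dk$, and let $R(z)$ be the
product of the truncations. Then $R$ is a matrix polynomial of degree at most
$4Dk$, all of its values have rank at most $r$, and
$\Pi\equiv\Sigma+R\pmod{z^{2Dk+1}}$. Since $\Pi(z)^{\otimes k}$ has degree at
most $2Dk$,
\[
\Pi(1)^{\otimes k}=\sum_{j=0}^{2Dk}\,[z^j]\bigl(\Sigma(z)+R(z)\bigr)^{\otimes k}.
\]
Expand the Kronecker power and group the terms by the number $i$ of factors
$R$. Reordering Kronecker factors only permutes rows and columns, so
Lemma~\ref{lem:basic} gives
\begin{equation}\label{eq:expand}
\mu(\Pi(1))^k\le\sum_{i=0}^k\binom ki\sum_{\substack{a,b\ge0\\a+b\le2Dk}}
\mu\bigl([z^a]\Sigma(z)^{\otimes(k-i)}\bigr)\;
\mu\bigl([z^b]R(z)^{\otimes i}\bigr).
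\end{equation}

\emph{Bounding the two factors.}
The matrix $[z^a]\Sigma(z)^{\otimes(k-i)}$ has order $N^{k-i}$. It is a sum of
Kronecker products of coefficients of $\Sigma$, one for each way of writing $a$
as an ordered sum of $k-i$ nonnegative integers. There are at most $2^{a+k}$
such products, and each has at most $2^{a+k}$ nonzero entries per row. As
$a\le2Dk$, the sum has at most $2^{(4D+2)k}$ nonzero entries per row. By
Lemma~\ref{lem:sparse},
\[
\mu\bigl([z^a]\Sigma(z)^{\otimes(k-i)}\bigr)\le\iota^{k-i}\,2^{(4D+2)k\ell}.
\]

The polynomial $R(z)^{\otimes i}$ has degree at most $4Dk^2$. Each of its
coefficients is therefore a linear combination of $4Dk^2+1$ of its values.
Every value is the $i$th Kronecker power of a matrix of rank at most $r$. By
Lemma~\ref{lem:basic},
\[
\mu\bigl([z^b]R(z)^{\otimes i}\bigr)\le(4Dk^2+1)\,\eta^i.
\]

Substituting both bounds into~\eqref{eq:expand} yields
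\[
\mu(\Pi(1))^k\le(2Dk+1)^2\,(4Dk^2+1)\,(\iota+\eta)^k\,2^{(4D+2)k\ell}.
\]
Taking $k$th roots and letting $k\to\infty$ gives
$\mu(\Pi(1))\le(\iota+\eta)2^{(4D+2)\ell}$. Together with~\eqref{eq:first},
this proves the proposition.
\end{proof}

It remains to choose the width of the rectangle.

\thmcharacters*
\begin{proof}
Put $n=\log N$ and $s=\EC(F_\Gamma)$, and choose
\[
\ell=\frac4{\sqrt n},\qquad D=\Bigl\lceil\frac{2^{26}s}{N}\Bigr\rceil.
\]
Then $4s/D\le2^{-24}N$. As $n\to\infty$, both $h$ and $\delta$ tend to $1$,
and both $n(1-h)$ and $n(1/h-1)$ tend to $8$. With the notation of
Proposition~\ref{prop:upper}, and using Lemma~\ref{lem:rank}, we get
\[
\log\iota=-\frac{n(1-h)}{\delta}=-8+o(1),\qquad
\log\eta\le\frac{n(1/h-1)-12h}{\delta}=-4+o(1).
\]
So $\iota,\eta\le1/8$ once $N$ exceeds an absolute constant.
Propositions~\ref{prop:one} and~\ref{prop:upper} then give
\[
1\le\tfrac18+\tfrac14\,2^{(4D+2)\ell},
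\]
which forces $(4D+2)\ell>1$. Consequently
$2^{28}s/N+6\ge4D+2>\sqrt n/4$. For $\sqrt n\ge48$ this implies
$s\ge2^{-31}N\sqrt n$.
\end{proof}

\section{A gap in the complexity of Kronecker powers}\label{sec:gap}

In this section we transfer the bound from character tables to Kronecker
products, and we prove Theorems~\ref{thm:products} and~\ref{thm:gap}. The
transfer rests on the fact that any invertible non-monomial matrix, together
with the monomial matrices, generates $\GL_q(\C)$ in a bounded number of steps.
We use the standard argument for groups generated by connected
subgroups~\cite[\S2.2]{Bor}, and spell it out to keep track of the length.

\begin{lemma}\label{lem:generate}
Let $M\in\GL_q(\C)$ be a matrix that is not monomial. Every element of
$\GL_q(\C)$ is a product of $2q^2$ matrices of the form $WMW'M^{-1}W''$, with
$W,W',W''$ monomial.
\end{lemma}
\begin{proof}
Let $T$ be the group of invertible diagonal matrices. Let $\mathcal F$ consist
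of $T$ and the groups $WMTM^{-1}W^{-1}$, where $W$ is a permutation matrix.
These are irreducible closed subgroups of $\GL_q(\C)$, and all their elements
have the stated form.

Choose $H_1,H_2,\ldots\in\mathcal F$ one at a time so that the Zariski closure
of $H_1\cdots H_j$ grows strictly, for as long as this is possible. These
closures are irreducible, so the process stops after $k\le q^2$ steps. The
final closure $G$ satisfies $GH\subseteq G$ for all $H\in\mathcal F$, and hence
$GG\subseteq G$. A closed submonoid of an algebraic group is a subgroup. Thus
$G$ is the smallest closed subgroup containing all members of $\mathcal F$. In
particular, it is normalized by the permutation matrices.

The Lie algebra of $G$ contains the space $\mathfrak t$ of diagonal matrices.
It also contains $M\mathfrak tM^{-1}$, which differs from $\mathfrak t$ because
$M$ is not monomial. Being stable under conjugation by $T$, it contains an
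off-diagonal matrix unit. Being stable under permutations, it contains all of
them. So $G=\GL_q(\C)$.

The constructible set $\mathcal U=H_1\cdots H_k$ therefore contains a dense
open subset of $\GL_q(\C)$. For each $g\in\GL_q(\C)$ the sets $\mathcal U$ and
$g\,\mathcal U^{-1}$ meet, so $g\in\mathcal U\mathcal U$. Padding with identity
matrices gives exactly $2q^2$ factors.
\end{proof}

\thmproducts*
\begin{proof}
Implicit complexity has three elementary properties on invertible $N\times N$
matrices. Joining two systems gives $\EC(KK')\le\EC(K)+\EC(K')$. Exchanging $x$
and $y$ gives $\EC(K^{-1})=\EC(K)$. Finally, $\EC(W)\le N$ for monomial $W$.

Put $K=M_1\otimes\dots\otimes M_m$. For each $j$, use
Lemma~\ref{lem:generate} to express the character table of $\Z/q\Z$ in terms of
$M_j$, and take the Kronecker product of these $m$ expressions. A Kronecker
product of monomial matrices is monomial. So the character table of
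$\Gamma=(\Z/q\Z)^m$ is a product of $2q^2$ matrices $WKW'K^{-1}W''$ with
$W,W',W''$ monomial. It follows that
\[
\EC(F_\Gamma)\le2q^2\bigl(2\EC(K)+3N\bigr).
\]
Theorem~\ref{thm:characters} now gives the claim with $c=2^{-33}$.
\end{proof}

\thmgap*
\begin{proof}
The conditions on $M$ in (a) and (b) are complementary. In case~(b), the bound
follows from Theorem~\ref{thm:products} and~\eqref{eq:EL}.

If $M$ is monomial, then so is $M^{\otimes m}$, and $N$ gates suffice. Suppose
finally that $M$ has rank $\rho<d=\max(p,q)$. Write $M=UV$, where $U$ has size
$p\times\rho$ and $V$ has size $\rho\times q$. Yates's algorithm computes the
$m$th Kronecker power of an $a\times b$ matrix by applying that matrix
$\sum_{j=0}^{m-1}a^jb^{m-1-j}$ times. For each of $U$ and $V$, one dimension is
at most $d$ and the other is at most $d-1$. The number of applications is thus
at most
\[
\sum_{j=0}^{m-1}d^j(d-1)^{m-1-j}\le d^m=N.
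\]
Each application takes a constant number of gates, and
$M^{\otimes m}=U^{\otimes m}V^{\otimes m}$. Hence $\LC(M^{\otimes m})=O(N)$.
\end{proof}

\section{Open problems}

We end with three questions that the method leaves open.

\begin{enumerate}
\item Is the bound in Theorem~\ref{thm:gap}(b) attained up to a constant
factor? By the proof of Theorem~\ref{thm:products}, the Kronecker powers of all
invertible non-monomial $q\times q$ matrices have the same implicit complexity,
up to a factor depending only on $q$. In that model one base of each size
therefore decides the question.
\item Can one prove a bound of order $N\log N$ for some explicit matrix with
entries in $\{0,1\}$? In our proof, Lemma~\ref{lem:rank} is useful at rank
$\varepsilon N$, for constant $\varepsilon$, only when $\ell^2\log N=O(1)$.
This is the source of the square root.
\item Can implicit complexity be asymptotically smaller than linear complexity
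for a Kronecker power? Proposition~\ref{prop:upper} treats circuits and systems
alike, so it cannot separate the two.
\end{enumerate}

\end{document}
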